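\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,stmaryrd}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\Aa}{\mathfrak a}
\newcommand{\g}{\mathfrak g}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Nonvanishing of Rankin--Selberg Twists of a Fixed Ordinary Form on $GL_{n+1}$}
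\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $\pi$ be a fixed automorphic representation of a definite unitary group $U(n+1)$ over $\Q$, which has generic parameter and is ordinary at a split prime $p>n$. We prove that the central Rankin--Selberg value of $\pi$ against $\sigma$ is nonzero for a positive proportion of the forms $\sigma$ on $U(n)$ of level $p^j$, as $j\to\infty$ with a suitable weight and tame level fixed. The proof constructs Hecke operators whose leading terms in a mod $p$ completed group ring are explicit polynomials.
\end{abstract}

\section{Introduction}
\label{sec1}

Let $\Pi$ be a fixed automorphic representation of $GL_{n+1}$, and let $\Sigma$ run over a family of cusp forms on $GL_n$. A basic problem is to decide how often the central value $L(1/2,\Pi\times\Sigma)$ is nonzero. When both forms are conjugate self-dual the root number is $\pm1$, and one expects its sign to account for almost all of the vanishing.

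For $n=1$ and twists of $p$-power conductor this is well understood. Rohrlich \cite{Ro} treated cyclotomic twists of a modular form. The conjugate self-dual case is that of anticyclotomic twists, where Mazur's nonvanishing conjecture was proved by Vatsal \cite{Va} for definite quaternion algebras, and its analogue for Heegner points by Cornut \cite{Co}.

Much less is known for $n\ge2$. The Gan--Gross--Prasad conjecture, proved by W. Zhang \cite{Zh}, Beuzart-Plessis, Liu, Zhang and Zhu \cite{BLZZ} and Beuzart-Plessis, Chaudouard and Zydor \cite{BCZ} in increasing generality, shows that a nonvanishing conjugate self-dual twist exists. Nelson and Venkatesh \cite{NV} evaluate a first moment of Gan--Gross--Prasad periods in the spectral aspect, with the form on the larger group fixed, and Khan \cite{Kh} obtains nonvanishing for $GL_3\times GL_2$ in the level aspect from a mean value. For a fixed form on a definite orthogonal group, Wen \cite{We} has recently found $\gg \Delta^\eta$ nonvanishing twists on the stabiliser of a line of complexity $\Delta$, for some $\eta>0$. Michel, Ramakrishnan and Yang \cite{MRY} prove quantitative nonvanishing for $U(2,1)\times U(1,1)$ when it is the larger form that varies. None of these results gives a positive proportion of the twists of a fixed form on the larger group. The usual route to such a statement is a mollified second moment, and in the families below the conductor is as large as the fourth power of the size of the family.

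In this paper we obtain a positive proportion for every $n$, provided the fixed form is ordinary at $p$. Informally, there are about $p^{jn(n+1)/2}$ forms of level $p^j$ and given weight on a definite $U(n)$, and we show that
\[
\#\{\Sigma \text{ of level } p^j : L(1/2,\Pi\times\Sigma^\vee)\neq0\}\gg p^{jn(n+1)/2}.
\]
No moment is computed. We restrict the fixed form to $U(n)$ and show that many Hecke translates of the restriction map are linearly independent mod $p$. This rests on a second theorem, about the mod $p$ Hecke algebra of $U(n)$. The two results are stated in the next two subsections.

\subsection{Nonvanishing in the Level Aspect}
\label{sec11}

Let $n\ge2$, let $E\subset\C$ be an imaginary quadratic field, and let $W$ be a positive definite Hermitian space of dimension $n$ over $E$. We put $\bH=U(W)$ and $\bG=U(W\oplus E)$, where $E$ carries the norm form. Let $p>n$ be a prime which splits in $E$, and fix an isomorphism $\overline\Q_p\simeq\C$. This determines a place $\mathfrak p$ of $E$. After a choice of basis it identifies $\bH(\Q_p)\subset\bG(\Q_p)$ with the upper left block $GL_n(\Q_p)\subset GL_{n+1}(\Q_p)$, and it identifies the irreducible representations of $\bH(\R)$ and $\bG(\R)$ with irreducible algebraic representations $V_\mu$ of $GL_n$ and $V_\lambda$ of $GL_{n+1}$. We write
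\[
K_j=1+p^jM_n(\Z_p),\qquad D=n(n+1)/2.
\]

We use the following known results.

\begin{itemize}
\item[(A)] By the endoscopic classification \cite{Mok,KMSW,CZ}, an automorphic representation $\sigma$ of $\bH$ has a base change $\Sigma$ to $GL_n(\A_E)$, and $\sigma_\ell\simeq\Sigma_{\mathfrak l}$ at each split prime $\ell=\mathfrak l\overline{\mathfrak l}$. Likewise $\pi$ on $\bG$ has a base change $\Pi$. We say that $\pi$ has \emph{generic parameter} if $\Pi$ is an isobaric sum of distinct conjugate self-dual cusp forms.

\item[(B)] Each $\sigma$ has a continuous Galois representation $r_\sigma:G_E\to GL_n(\overline\Q_p)$, whose traces of Frobenius at almost all split primes are the eigenvalues on $\sigma$ of fixed spherical Hecke operators with $\Z_p$ coefficients \cite{CH,Sh}. It is Hodge--Tate at $\mathfrak p$. We normalise it, dualising and twisting if necessary, so that its Sen operator at $\mathfrak p$ has eigenvalues $\mu_a+n-a$, $1\le a\le n$, when $\sigma_\infty\simeq V_\mu$.

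\item[(C)] If $\pi$ has generic parameter, $\Sigma$ is cuspidal, and the period
\begin{equation}
\label{period}
\int_{\bH(\Q)\backslash\bH(\A)}\phi(h)\overline{\phi'(h)}\,dh
\end{equation}
is nonzero for some $\phi\in\pi$ and $\phi'\in\sigma$, then $L(1/2,\Pi\times\Sigma^\vee)\ne0$ \cite{BCZ}.
\end{itemize}

Fix a weight $\mu$ and a compact open subgroup $U\subset\bH(\A_f^p)$. Our family $\cF_j=\cF_j(U,\mu)$ is the set of cuspidal $\Sigma$ which are base changes of some $\sigma$ with $\sigma_\infty\simeq V_\mu$ and $\sigma^{UK_j}\neq0$.

\begin{prop}
\label{size}
We have $|\cF_j|\ll p^{jD}$.
\end{prop}

Let $N\subset GL_{n+1}$ be the upper triangular unipotent group, and put $t=\operatorname{diag}(p^n,\ldots,p,1)$ and $N_k=t^kN(\Z_p)t^{-k}$. If $\pi_\infty\simeq V_\lambda$, we say as usual that $\pi$ is \emph{ordinary} at $p$ if the operator $U_t=\sum_{u\in N_0/N_1}ut$ has an eigenvalue $\alpha_0$ on $\pi_p^{N_0}$ for which $\alpha_0\lambda(t)$ is a $p$-adic unit. Our main result is the following.

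\begin{theorem}
\label{main}
Let $\pi$ be an automorphic representation of $\bG$ which has generic parameter and is ordinary at $p$, and let $V_\mu$ be any constituent of $\pi_\infty|_{\bH(\R)}$. If $U$ is sufficiently small, then for all large $j$
\[
\#\{\Sigma\in\cF_j : L(1/2,\Pi\times\Sigma^\vee)\ne0\}\gg p^{jD}\gg|\cF_j|.
\]
The implied constants do not depend on $j$.
\end{theorem}

The condition on $\mu$ is necessary for the period (\ref{period}) to be nonzero, and shrinking $U$ removes the local obstructions at the finite places. We assume nothing about the residual Galois representations. Unlike Vatsal's theorem for $n=1$, the result does not reach almost all twists of root number $+1$, and we make no attempt to compute the proportion.

\subsection{Symbols of Hecke Operators}
\label{sec12}

Let $\cX=\bH(\Q)\backslash\bH(\A_f)/U$ and fix $c\ge1$. The group $K_c$ is torsion free and acts on $\cX$ with finite stabilisers, so $\cX$ is a disjoint union of free orbits $x_1K_c,\ldots,x_hK_c$. Put $\Lambda=\Z_p\llbracket K_c\rrbracket$. A Hecke operator $T$ away from $p$ commutes with $K_c$, and so is given by a matrix $(T_{ba})\in M_h(\Lambda)$ through the formula
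\begin{equation}
\label{matrix}
(T\Phi)(x_ak)=\sum_b\int_{K_c}\Phi(x_bk'k)\,dT_{ba}(k').
\end{equation}
Let $\T\subset M_h(\Lambda)$ be the closed $\Z_p$-algebra generated by the spherical Hecke operators at the split primes $\ell\neq p$ at which $U$ is maximal. It is compact and commutative.

The graded ring of $\Lambda/p$ with respect to its maximal ideal is the polynomial ring $\F_p[\xi]$ in the entries of an $n\times n$ matrix $\xi$ (see section \ref{sec21}). If $P\in\F_p[\xi]$ is homogeneous, we say that $T$ has \emph{symbol} $P$ if, modulo $p$, it equals the scalar matrix $P$ plus terms of higher degree. Let $\xi^{(p)}$ be the matrix $(\xi_{ab}^p)$, and define $P_{d,i}\in\F_p[\xi]$ by
\[
\tr\big((\xi+s\xi^{(p)})^d\big)=\sum_{i=0}^dP_{d,i}(\xi)s^i .
\]
Note that $P_{d,d}=P_{d,0}^p$, and that there are $D$ pairs $(d,i)$ with $0\le i<d\le n$.

\begin{theorem}
\label{symbol}
For $0\le i<d\le n$ there is an element of $\T$ with symbol $P_{d,i}^q$, for some power $q$ of $p$.
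\end{theorem}

The $P_{d,i}$ are the argument shift polynomials of Mishchenko and Fomenko, with the shift taken to be $\xi^{(p)}$. The idea of extracting Frobenius twisted polynomials from the symbols of Casimir operators appears in work of Sorgdrager \cite{So}, who uses it to bound the dimension of Banach representations of $GL_2$. The identification of Casimir operators with invariants of the Sen operator over a Hecke algebra is due to Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS}, and to Pa\v sk\=unas and Quast \cite{PQ} for pseudocharacters. It is an identity between unbounded analytic functions. To reduce it mod $p$ we need to know the denominators precisely, and we shall show that the largest ones occur only on traces of high $p$-th powers.

To deduce theorem \ref{main}, we use ordinarity to describe the restriction of $\pi$ to $\bH$ by a vector in a coset module $\F\llbracket K_c/S\rrbracket^h$, where $\F$ is a finite field and $K_c/S$ has dimension $D$. The $P_{d,i}$ stay algebraically independent on this module. We then bound a rank in characteristic zero from below by counting leading monomials in a finite quotient of the module. This technique was used by Marshall \cite{Ma}, following Calegari and Emerton \cite{CE}, to bound cohomology from above.

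Section \ref{sec2} contains the proof of theorem \ref{symbol}. Proposition \ref{size} and theorem \ref{main} are proved in section \ref{sec3}, and in section \ref{sec4} we apply them to symmetric powers of elliptic curves.

\section{Symbols of Hecke Operators}
\label{sec2}

We recall the structure of $\Lambda$ in section \ref{sec21}. Sections \ref{sec22} and \ref{sec23} are purely local, and expand the invariants of the Sen operator in traces of words in the Galois group. In section \ref{sec24} we use this to write a Casimir operator as a series of Hecke operators, which we reduce mod $p$ in section \ref{sec25}. We write $v$ for valuations normalised by $v(p)=1$, and $|x|=p^{-v(x)}$. Recall that $p$ is odd.

\subsection{Completed Group Rings}
\label{sec21}

The following facts may be found in \cite[Chapter 7]{DSMS}. The group $K_c$ is uniform. Let $\kappa_1,\ldots,\kappa_{n^2}$ be the elements $\exp(p^cE_{ab})$ in any order, where $E_{ab}$ are the elementary matrices, and put $z_i=\kappa_i-1$. Every element of $K_c$ is uniquely a product $\prod\kappa_i^{y_i}$ with $y_i\in\Z_p$. Every element of $\Lambda$ is uniquely a series $\sum c_\beta z^\beta$ in ordered monomials with $c_\beta\in\Z_p$, and $c_\beta$ is the integral of the function $\binom y\beta$. The powers of the maximal ideal are
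\[
\m^k=\Big\{\sum c_\beta z^\beta : v(c_\beta)+\deg z^\beta\ge k\Big\}.
\]
The graded ring of $\Lambda/p$ is $\F_p[\xi]$, where $\xi_{ab}$ is the class of $\exp(p^cE_{ab})-1$.

For matrices of formal series in the $z^\beta$ with $\Q_p$ coefficients, we write $f\equiv g \bmod (p^a,k)$ if all coefficients of $f-g$ of degree less than $k$ lie in $p^a\Z_p$. In particular, elements of $M_h(\m^{k+a})$ vanish mod $(p^a,k)$.

\begin{lemma}
\label{power}
Let $f\in M_h(\Lambda)$ and $\theta>\theta'>0$, and suppose that $f^{k_0}\equiv0\bmod(p,\theta k_0)$ for some $k_0\geq 1$. Then for any $a$ we have $f^k\equiv0\bmod(p^a,\theta'k)$ for all large $k$.
\end{lemma}

\begin{proof}
Write $f^{k_0}=f_1+pf_2$ with $f_1\in M_h(\m^{\lceil\theta k_0\rceil})$. In the expansion of $(f_1+pf_2)^{\lfloor k/k_0\rfloor}$, each term is divisible by $p^a$ or has at least $\lfloor k/k_0\rfloor-a$ factors $f_1$. The latter terms lie in $M_h(\m^{k'})$ with $k'=\theta k-O(1)$.
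\end{proof}

\subsection{A Bound for the Sen Operator}
\label{sec22}

Let $F_0$ be the completion of the maximal unramified extension of $\Q_p$, let $\zeta_m$ be compatible primitive $p^m$-th roots of unity, and put $\epsilon_m=v(\zeta_m-1)$. Fix $e$ prime to $p$. For $m\ge1$ let $F_m$ be the unique extension of $F_0(\zeta_m)$ of degree $e$. It has a uniformiser $\varpi_m$ with $\varpi_m^e=\zeta_m-1$. We put $F=F_1$, so that $F_m=F(\zeta_m)$. Let $\chi$ be the cyclotomic character, and let $\gamma$ be the generator of $\Gamma=\operatorname{Gal}(F_\infty/F)$ with $\chi(\gamma)=1+p$.

If $V$ is a finite dimensional $\Q_p$-representation of $G_F$, Sen \cite{Sen} shows that the union of the finite dimensional $\Gamma$-stable $F$-subspaces of $(V\otimes\C_p)^{G_{F_\infty}}$ is an $F_\infty$-form of $V\otimes\C_p$. On each such subspace, $g\in\Gamma$ close to $1$ acts as $\exp(\Theta\log\chi(g))$. The Sen operator $\Theta$ is $\C_p$-linear, commutes with $G_F$, and is functorial in $V$.

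Suppose that $V$ has an ultrametric norm. It then has an orthogonal basis, which we use to extend the norm to $V\otimes\C_p$. We call $V$ \emph{$\epsilon$-small} if $\|g-1\|\le p^{-\epsilon}$ on $V$ for all $g\in G_F$.

\begin{prop}
\label{senbound}
If $V$ is $\epsilon$-small and $0<\epsilon\le1$, then $\|\Theta\|\ll1/\epsilon$. The implied constant depends only on $p$.
\end{prop}

\begin{proof}
We follow the method of Tate and Sen, keeping track of the constants. Choose $m\ge2$ with $\epsilon\ll\epsilon_m\le\epsilon/10$.

For $M\ge m$, the elements $(\zeta_{M+1}-1)^i$ with $0\le i<p$ form an orthogonal basis of $F_{M+1}$ over $F_M$. Hence the coordinates of $x\in F_{M+1}$ in the basis $\zeta_{M+1}^i$ have valuation at least $v(x)-(p-1)\epsilon_{M+1}$. As $\sum_{M\ge m}(p-1)\epsilon_{M+1}=\epsilon_m$, we obtain a decomposition
\[
\widehat F_\infty=F_m\oplus\widehat{\bigoplus_{M\ge m,\ 0<i<p}}\zeta_{M+1}^iF_M ,
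\]
and the least valuation $v'(x)$ of the components of $x$ satisfies $v'\le v\le v'+\epsilon_m$.

The ratio $\gamma(\varpi_M)/\varpi_M$ is a $1$-unit, because $\gamma$ has $p$-power order on $F_M$. Its $e$-th power is $1+\zeta_M(\zeta_{M-1}-1)/(\zeta_M-1)$. It follows that $\gamma-1$ raises valuations on $F_M$ by at least $(p-1)\epsilon_M\ge2\epsilon_M$. The formula
\[
(\gamma-1)(\zeta_{M+1}^ix)=\zeta_{M+1}^i\big((\zeta_M^i-1)\gamma x+(\gamma-1)x\big)
\]
then shows that $\gamma-1$ is bijective on $\zeta_{M+1}^iF_M$ for $0<i<p$, and raises valuations there by exactly $\epsilon_M\le\epsilon_m$.

Let $\rho$ denote the action on $V$. There is $B\in\End V\otimes\C_p$ with $v(B-1)\ge\epsilon/2$ such that $B^{-1}\rho(g)g(B)=1$ for $g\in G_{F_\infty}$. This is the averaging argument of \cite[\S3.2]{BC}. It applies to the operator norm without change, and the loss is as small as we like because each finite extension of $F_\infty$ has elements of trace $1$ and valuation arbitrarily close to $0$ \cite{Ta}. The isometry $B$ identifies $V\otimes\widehat F_\infty$ with $(V\otimes\C_p)^{G_{F_\infty}}$. Under it, $\gamma-1$ becomes an operator $\Delta$ which differs from $1\otimes(\gamma-1)$ by a map raising $v$ by $\epsilon/2$, and hence raising $v'$ by $4\epsilon_m$.

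Write $V\otimes\widehat F_\infty=Z_1\oplus Z_2$, where $Z_1=V\otimes F_m$ and $Z_2$ is the sum of the other terms. With respect to $v'$, the blocks of $\Delta$ satisfy
\[
v'(\Delta_{11})\ge2\epsilon_m,\qquad v'(\Delta_{12}),\,v'(\Delta_{21})\ge4\epsilon_m,\qquad v'(\Delta_{22}^{-1})\ge-\epsilon_m .
\]
The graph of an $F$-linear map $Q:Z_1\to Z_2$ is stable under $\Delta$ if
\[
Q=\Delta_{22}^{-1}(Q\Delta_{11}+Q\Delta_{12}Q-\Delta_{21}).
\]
The right side is a contraction on the set $v'(Q)\ge3\epsilon_m$, so there is a solution in this set. Its graph is finite dimensional and $\Gamma$-stable, and on it $\Delta$ raises $v'$ by at least $2\epsilon_m$. Therefore $\Theta=\log(1+\Delta)/\log(1+p)$ on the graph, and for $x\in V$ we have
\[
\|\Theta(x+Qx)\|\le p\max_{k\ge1}\big(kp^{-2k\epsilon_m}\big)\|x\|\ll\|x\|/\epsilon .
\]
Since $\|Qx\|<\|x\|$ for $x\neq0$, the map $x\mapsto x+Qx$ sends an orthogonal basis of $V$ to an orthogonal basis of $V\otimes\C_p$ with the same norms. The proposition follows.
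\end{proof}

\subsection{An Expansion in Cyclic Words}
\label{sec23}

The residue field of $F$ is algebraically closed, so $G_F$ has cohomological dimension $1$, and its maximal pro-$p$ quotient $\cG$ is free on a family $(g_i)$ tending to $1$ \cite{Se}. Put $X_i=g_i-1$, and $X_w=X_{i_1}\cdots X_{i_k}$ for a word $w=(i_1,\ldots,i_k)$. Let $l(w)$ be the length of $w$. If $w$ is nonempty, let $\nu(w)$ be the largest integer such that $w$ is a $\nu(w)$-th power.

\begin{prop}
\label{words}
Fix $d\ge1$. There are $a_w\in\C_p$, indexed by the nonempty words up to rotation, with
\begin{equation}
\label{aw}
|\nu(w)a_w|\ll l(w)^{d-1},
\end{equation}
such that for any finite extension $L/\Q_p$ and any continuous $\rho:\cG\to GL_n(L)$,
\[
\tr\Theta^d=\sum_wa_w\tr\rho(X_w)\quad\text{in }\C_p\otimes_{\Q_p} L.
\]
\end{prop}

\begin{proof}
For a finite set $J$ of indices, let $A_{J,k}$ be the quotient of the free algebra $A=\Q_p\langle X_i\rangle$ by the words which have length greater than $k$ or involve a letter outside $J$. The group $\cG$ acts on it by left multiplication. The Sen operator commutes with right multiplication, and so is left multiplication by an element $\sum c_wX_w$. By functoriality, $c_w\in\C_p$ does not depend on $J$ or $k$, the constant term is $0$, and
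\begin{equation}
\label{theta}
\Theta=\sum_wc_wX_w
\end{equation}
on every finite dimensional $A_{J,k}$-module. If we make the $X_w$ orthogonal with $v(X_w)=l(w)/k$, then $A_{J,k}$ is $1/k$-small. Proposition \ref{senbound} with $k=l(w)$ gives $|c_w|\ll l(w)$.

We claim that (\ref{theta}) also holds on the space $V$ of $\rho$. The image of $\rho$ lies in a pro-$p$ Iwahori subgroup, so $V$ is $\epsilon$-small for some norm and some $\epsilon$. Give $A$ the norm with $v(X_w)=l(w)\epsilon/2$, and give its image $A'$ in $A_{J,k}\times\End V$ the quotient norm. Then $A'$ is an $\epsilon/2$-small representation. Its Sen operator is therefore multiplication by the image of a finite sum $\sum c'_wX_w$ with $|c'_w|\ll\epsilon^{-1}p^{l(w)\epsilon/2}$. This sum acts on $V$ as $\Theta$, and $c'_w=c_w$ for the words which survive in $A_{J,k}$. As $p^{l(w)\epsilon/2}\|\rho(X_w)\|\to0$ when $w$ leaves finite sets, the claim follows on letting $J$ and $k$ grow.

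Now raise (\ref{theta}) formally to the $d$-th power, and let $a_w$ be the sum of the coefficients of the distinct rotations of $w$. This gives the trace formula, and it remains to prove (\ref{aw}).

Let $w=(i_1,\ldots,i_k)$ and $R=\Q_p[\eta]/(\eta^2)$. Define a representation $\tilde\rho$ on $R^k$ by
\[
X_i=\sum_{a<k,\ i_a=i}E_{a,a+1}+\eta\,\delta_{i,i_k}E_{k,1}.
\]
For a nonempty word $w'$, the trace of $X_{w'}$ is $\eta\nu(w)$ if $w'$ is a rotation of $w$, and $0$ otherwise. The Sen operator of $\tilde\rho$ therefore satisfies
\begin{equation}
\label{dual}
\tr\tilde\Theta^d=\eta\,\nu(w)a_w .
\end{equation}
This trace is Galois invariant, so $a_w\in F$. Write $\tilde\rho(g)=(1+\eta\omega(g))\rho_0(g)$, with $\omega(g)$ and $\rho_0(g)$ in $M_k(\Z_p)$. The representation $\rho_0$ is $1/k$-small for the norm in which the $a$-th basis vector has valuation $-a/k$. This norm is within a factor $p$ of the standard one, so the Sen operator $\Theta$ of $\rho_0$ has entries $\ll k$. Hence
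\[
b(g)=\tr(\Theta^{d-1}\omega(g))
\]
is a continuous cocycle $G_F\to\C_p$ with $|b(g)|\ll k^{d-1}$.

To find its class, use Sen's theory to write
\[
\tilde\rho(g)=\tilde B\exp\big((\Theta_0+\eta\Theta_1)\log\chi(g)\big)g(\tilde B)^{-1}
\]
on an open subgroup of $G_F$, where $\tilde B=(1+\eta B_1)B_0\in GL_k(\C_p\otimes R)$ and $\Theta=B_0\Theta_0B_0^{-1}$. Comparing coefficients of $\eta$, and using $\rho_0(g)g(\Theta)\rho_0(g)^{-1}=\Theta$, we find that
\[
b(g)=\tr(\Theta_0^{d-1}\Theta_1)\log\chi(g)+(1-g)\tr(\Theta^{d-1}B_1)
\]
on this subgroup. By (\ref{dual}), $d\tr(\Theta_0^{d-1}\Theta_1)=\nu(w)a_w$. Restriction to an open subgroup is injective on $H^1(G_F,\C_p)$, so the class of $b$ is $d^{-1}\nu(w)a_w\log\chi$.

Tate \cite{Ta} proved that $H^1(G_F,\C_p)$ is the line $F\log\chi$. The natural map from $F\oplus\C_p/F$ to the Banach space of continuous cocycles is thus a continuous bijection, and its inverse is bounded by the open mapping theorem. Therefore $|\nu(w)a_w|\ll\sup_g|b(g)|\ll k^{d-1}$.
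\end{proof}

\subsection{Casimir Operators as Hecke Series}
\label{sec24}

We first recall the passage between complex and $p$-adic forms \cite[\S3.2]{E1}. An algebraic automorphic form of weight $\mu$ is a smooth function $\phi:\bH(\A_f)\to V_\mu^\vee$ with $\phi(\delta g)=\delta\phi(g)$ for $\delta\in\bH(\Q)$. Together with a vector $\mathbf v\in V_\mu$, it gives both a complex automorphic form and a continuous function on $\bH(\Q)\backslash\bH(\A_f)$:
\begin{equation}
\label{avatar}
g\mapsto\langle\phi(g_f),g_\infty\mathbf v\rangle,\qquad g\mapsto\langle\phi(g),g_p\mathbf v\rangle .
\end{equation}
In this way the locally algebraic functions on $\cX$ are identified with the sum of the spaces $\sigma_f^U\otimes\sigma_\infty$. The algebra $\T$ acts on each summand by a continuous character $x_\sigma$. Locally algebraic functions are dense and $\T$ is compact, so these characters embed $\T$ as a closed subring of $\prod_\sigma\overline\Z_p$. By (B) and the Chebotarev density theorem there is a continuous function $\tau:G_E\to\T$ with $x_\sigma\circ\tau=\tr r_\sigma$. We extend it linearly to group rings.

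Put $\Aa_k=\T\cap M_h(\m^k)$. These are ideals of finite index, $p\in\Aa_1$, and $\Aa_k\Aa_{k'}\subset\Aa_{k+k'}$. The function $\tau\bmod\Aa_1$ factors through a finite quotient of $G_E$. We regard $G_{F_0}$ as the inertia group at $\mathfrak p$, and choose $e$ so that the image of $G_F$ in this quotient is a $p$-group. As $p>n$, traces determine characteristic polynomials, so each element of $r_\sigma(G_F)$ is residually unipotent. Thus the $r_\sigma|_{G_F}$, and $\tau|_{G_F}$, factor through $\cG$.

\begin{lemma}
\label{decay}
There is an integer $l_0$ such that $\tau(X_w)\in\Aa_{\lfloor l(w)/l_0\rfloor}$ for all $w$.
\end{lemma}

\begin{proof}
Let $R$ be the image of $\T[\cG]$ in $\prod_\sigma\End r_\sigma$, and let $J$ be the image of the augmentation ideal. Then $\tau$ is a $\T$-linear map $R\to\T$. The augmentation ideal of a finite $p$-group is nilpotent mod $p$, so $\tau(J^k)\subset\Aa_1$ for some $k$. By Newton's identities and the Cayley--Hamilton theorem, every $y\in J^k$ satisfies $y^n\in\Aa_1R$. The Nagata--Higman theorem \cite{Hi} states that an algebra in characteristic $p>n$ satisfying $y^n=0$ identically is nilpotent of index at most $2^n$. Hence $J^{l_0}\subset\Aa_1R$ for $l_0=2^nk$, which gives the lemma.
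\end{proof}

Fix $d\le n$. By the Harish-Chandra isomorphism there is a central element $\Omega$ of the enveloping algebra of $\mathfrak{gl}_n(\Q_p)$ which has degree $d$ and leading term $\tr\xi^d$, and which acts on $V_\mu$ by $\sum_a(\mu_a+n-a)^d$. The elements $\log\kappa_i$ are the $p^cE_{ab}$, so we may write $p^{cd}\Omega$ as an ordered polynomial $Q(\log\kappa_1,\ldots,\log\kappa_{n^2})$ with leading term $\tr\xi^d$.

\begin{lemma}
\label{casimir}
There are $b_w\in\Q_p$ satisfying (\ref{aw}) such that
\begin{equation}
\label{identity}
Q\big(\log(1+z_1),\ldots,\log(1+z_{n^2})\big)\cdot\mathrm{Id}=\sum_wb_w\tau(X_w).
\end{equation}
The sum converges, and the equality holds, for each coefficient of $z^\beta$.
\end{lemma}

\begin{proof}
Let $b_w$ be the image of $p^{cd}a_w$ under a continuous $\Q_p$-linear projection $\C_p\to\Q_p$. By (B), the value of $\tr\Theta^d$ for $r_\sigma$ is an integer, namely the eigenvalue of $\Omega$ on $\sigma_\infty$. Proposition \ref{words} therefore gives $p^{cd}\Omega\Phi=\sum b_w\tau(X_w)\Phi$ for every locally algebraic $\Phi$. We apply this to functions which are polynomial on one orbit $x_bK_c$ and zero on the others, and evaluate at $x_a$. By (\ref{matrix}), the matrices of distributions $p^{cd}\Omega\cdot\mathrm{Id}$ and $\sum b_w\tau(X_w)$ agree on polynomials in the matrix entries of $K_c$.

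The map $y\mapsto p^{-c}(\prod\kappa_i^{y_i}-1)$ is given by restricted power series over $\Z_p$, and is the identity mod $p$. These polynomials are thus dense in the Tate algebra $\Q_p\langle y\rangle$. As a functional on this algebra, $z^\beta$ has norm at most $|\beta!|$, so the norms of the elements of $\m^k$ decay exponentially in $k$. We have $|b_w|\ll l(w)^d$, and $\tau(X_w)\to0$ among words of a fixed length. By lemma \ref{decay}, the series converges in the dual of $\Q_p\langle y\rangle$, and we may evaluate both sides on $\binom y\beta$. An ordered monomial in the $\log\kappa_i$ is a partial derivative at $y=0$. Its value on $\binom y\beta$ is the coefficient of $z^\beta$ in the same monomial in the $\log(1+z_i)$, and (\ref{identity}) follows.
\end{proof}

\subsection{Proof of Theorem \ref{symbol}}
\label{sec25}

Fix $0\le i<d$, and put $\delta=d+i(p-1)$, the degree of $P_{d,i}$, and $\delta^+=\delta+p-1$. Let $q=p^r$ with $r$ large, and let $G_r$ be either side of (\ref{identity}) multiplied by $p^{dr+i}$. All constants below are independent of $r$.

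We first use the left side to show that
\begin{equation}
\label{left}
G_r\text{ is integral in degrees}<\delta^+q,\qquad G_r\equiv P_{d,i}(z^q)\cdot\mathrm{Id}\bmod(p,\delta q+1).
\end{equation}
The leading term of $Q$ contributes integer multiples of $p^{dr+i}z_{a_1}^{k_1}\cdots z_{a_d}^{k_d}/k_1\cdots k_d$. If $\sum v(k_s)>dr+i$, then $\sum k_s\ge\delta^+q$ by convexity. If $\sum v(k_s)=dr+i$, then $\sum k_s\ge\delta q$, with equality exactly when $i$ of the $k_s$ equal $pq$ and the others equal $q$. These last terms sum to $P_{d,i}(z^q)$ mod $p$. The lower terms of $Q$ involve at most $d-1$ logarithms, so in degrees less than $\delta^+q$ they contribute coefficients of valuation at least $r-O(1)$. This proves (\ref{left}).

We turn to the right side. If $l(w)\ge2l_0\delta^+q$, lemma \ref{decay} shows that the coefficients of $\tau(X_w)$ of degree less than $\delta^+q$ have valuation at least $l(w)/2l_0-1$. Since $|b_w|\ll l(w)^d$, these words contribute $0$ to $G_r$ mod $(p,\delta^+q)$. For the remaining words, (\ref{aw}) gives
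\[
v(p^{dr+i}b_w)\ge r-v(\nu(w))-O(1).
\]
As $\nu(w)\le l(w)\ll q$, this is at least $-C$ for a constant integer $C\ge0$. Moreover there is a constant $r_0$ such that it is positive unless $w$ is a $p^{r-r_0}$-th power. Therefore $p^CG_r$ is congruent mod $(p^{C+1},\delta^+q)$ to a finite $\Z$-linear combination of elements $\tau(X_u^{p^{r-r_0}})$.

For any $m$, the elements $\sum_{k\le m}p^kf_k^{p^{m-k}}$ with $f_k\in\T$ form a subring of $\T$, because they are the image of the $m$-th ghost map on Witt vectors. This subring contains $\tau(X_u^{p^m})$. Indeed, the $p^m$-th power sum of $n$ variables is the ghost component of the sum of their Teichm\"uller lifts. The Witt coordinates of this sum are integral symmetric polynomials, and the coefficients of the characteristic polynomial of $X_u$ lie in $\T$ because $p>n$. We conclude that there are $f_0,\ldots,f_C\in\T$ with
\begin{equation}
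\label{witt}
p^CG_r\equiv\sum_{k=0}^Cp^kf_k^{p^{r-r_0-k}}\bmod(p^{C+1},\delta^+q).
\end{equation}

If $f\equiv f'\bmod\Aa_B$, the binomial theorem gives $f^{p^m}\equiv f'^{p^m}$ modulo $p^{C+1}\T+\Aa_{Bp^{m-C}}$. Hence (\ref{witt}) depends only on the classes of the $f_k$ in the finite ring $\T/\Aa_B$, where $B=2\delta^+p^{r_0+2C}$. We may therefore fix $f_0,\ldots,f_C$ so that (\ref{witt}) holds for an infinite set of $r$, and from now on we take $r$ to be large in this set.

Choose $\delta^+=\theta_0>\theta_1>\cdots>\theta_C>\delta$. We show by induction on $k\le C$ that
\[
p^CG_r\equiv\sum_{k'=k}^Cp^{k'}f_{k'}^{p^{r-r_0-k'}}\bmod(p^{C+1},\theta_kq).
\]
The case $k=0$ is (\ref{witt}). Suppose it holds for some $k<C$. Dividing by $p^k$ and using the integrality in (\ref{left}), we see that $f_k^{p^{r-r_0-k}}\equiv0\bmod(p,\theta_kq)$. By lemma \ref{power}, this element vanishes mod $(p^{C+1},\theta_{k+1}q)$ for large $r$, which gives the next case.

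The case $k=C$ says that $f_C^{p^{r-r_0-C}}\equiv G_r\bmod(p,\theta_Cq)$. By (\ref{left}), this element of $\T$ has symbol $P_{d,i}^q$. \qed

\section{Nonvanishing in the Level Aspect}
\label{sec3}

In this section we prove proposition \ref{size} and theorem \ref{main}. We start with the property of the $P_{d,i}$ that will be needed. Let
\[
\mathcal R=\F_p[\xi]/(\xi_{ab}:1\le a\le b\le n-1),
\]
which is a polynomial ring in $D$ variables.

\begin{lemma}
\label{independent}
The images in $\mathcal R$ of the $P_{d,i}$ with $0\le i<d\le n$ are algebraically independent.
\end{lemma}

\begin{proof}
Rename the variables as $y_{ab}=\xi_{ba}$ for $1\le a<b\le n$ and $y_{0b}=\xi_{bn}$ for $1\le b\le n$, and put $y_{ab}(s)=y_{ab}+sy_{ab}^p$. The upper left block of $\xi$ of size $n-1$ is strictly lower triangular. The $d$-th coefficient of the characteristic polynomial of $\xi+s\xi^{(p)}$ is therefore, up to sign,
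\[
c_d(s)=\sum_{0=a_0<a_1<\cdots<a_d=n}y_{a_0a_1}(s)\cdots y_{a_{d-1}a_d}(s).
\]
As there are $D$ of the $P_{d,i}$, it suffices to show that a derivation $\partial$ of the fraction field of $\mathcal R$ which kills them is zero. Set $\partial s=0$. By Newton's identities $\partial c_d(s)=0$, and we also have $\partial y_{ab}(s)=\partial y_{ab}$.

We prove that $\partial y_{a,a+k}=0$ by induction on $k$. Take $d=n-k+1$. Every step in the sum defining $c_d$ has length at most $k$, and if one step has length $k$ then the others have length $1$. The inductive hypothesis gives
\[
\sum_{a=0}^{n-k}(\partial y_{a,a+k})Q_a(s)=0,\qquad Q_a(s)=\prod_{b<a}y_{b,b+1}(s)\prod_{b\ge a+k}y_{b,b+1}(s).
\]
The roots $s_a$ of the linear polynomials $y_{a,a+1}(s)$ are distinct, so $Q_a(s_a)\ne0$, while $Q_{a'}(s_a)=0$ for $a'>a$. The $Q_a$ are thus linearly independent, which completes the induction.
\end{proof}

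\subsection{Proof of Proposition \ref{size}}
\label{sec31}

The space of forms of weight $\mu$ and level $UK_{j+1}$ has dimension $\ll p^{jn^2}$, and $\sigma_p$ is generic when $\Sigma$ is cuspidal. The proposition is therefore a consequence of the following lemma. Its proof is the descent argument familiar from the theory of local character expansions, in the case of the regular orbit.

\begin{lemma}
If $\sigma_p$ is an irreducible generic representation of $GL_n(\Q_p)$ and $\sigma_p^{K_j}\ne0$ with $j\ge1$, then $\dim\sigma_p^{K_{j+1}}\gg p^{jn(n-1)/2}$, uniformly in $\sigma_p$ and $j$.
\end{lemma}

\begin{proof}
For real $s>0$, give $p^kE_{ab}$ the degree $k+s(b-a)$. Let $\g_{s,r}$ and $\g_{s,r+}$ be the lattices spanned by those elements of degree $\ge r$ and $>r$, and define the Moy--Prasad groups $G_s=1+\g_{s,s}$ and $G_{s+}=1+\g_{s,s+}$. Let $\psi_0$ be a character of $\Q_p$ which is trivial on $p\Z_p$ but not on $\Z_p$. The characters of $G_s/G_{s+}$ are given by $1+Y\mapsto\psi_0(\tr XY)$ for $X\in\g_{s,-s}/\g_{s,-s+}$. Let $\theta$ be the one given by $X_0=\sum E_{a+1,a}$, and let $\mathcal S$ be the set of $s$ for which $\theta$ occurs in $\sigma_p|_{G_s}$. For $s'$ close to $s$ we have $G_{s+}\subset G_{s'}\subset G_s$, so $\mathcal S$ is open.

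All large $s$ lie in $\mathcal S$. To see this, take a vector on which the Whittaker functional for $\psi_0(\sum Y_{a,a+1})$ is nonzero. It is fixed by the lower triangular part of $G_s$ when $s$ is large. By the Iwahori factorisation, averaging it against $\theta^{-1}$ over $G_s$ does not change the value of the functional.

Now suppose that $s\ge j$ is a limit of points $s'>s$ of $\mathcal S$. For $s'$ close to $s$, the group $G_{s'}/G_{s+}$ is the strictly upper triangular part of $G_s/G_{s+}$. Hence $\sigma_p$ contains a character of $G_s/G_{s+}$ given by an $X$ whose strictly lower triangular part is $X_0$. View $X$ as a homogeneous element of the associated graded matrix algebra. If it were not nilpotent, its coset would contain no nilpotent element, and $\sigma_p$ would have depth $s$ by \cite[Theorem 5.2]{MP}. This is impossible, as the depth is at most $j-1$. So $X$ is nilpotent. The matrix with columns $e_1,Xe_1,\ldots,X^{n-1}e_1$ is then unipotent, homogeneous of degree $0$, and conjugates $X$ to $X_0$. A lift of it to $\g_{s,0}^\times$ normalises $G_s$ and $G_{s+}$, so $s\in\mathcal S$.

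It follows that $j\in\mathcal S$. After conjugating by a diagonal matrix, this says that $\sigma_p$ contains the character $1+p^jY\mapsto\psi_0(\tr X_0Y)$ of $K_j/K_{j+1}$. Let $m=\lfloor(j+1)/2\rfloor$. The group $K_{j+1-m}/K_{j+1}$ is abelian, with dual $M_n(\Z/p^m)$. Its characters occurring in $\sigma_p^{K_{j+1}}$ form a conjugation invariant set, which contains some $X\equiv X_0\bmod p$. This matrix is cyclic, so it commutes with only $p^{mn}$ matrices. Its conjugacy class has $\gg p^{m(n^2-n)}\ge p^{jn(n-1)/2}$ elements.
\end{proof}

\subsection{The Measure Attached to an Ordinary Form}
\label{sec32}

We now assume the hypotheses of theorem \ref{main}. Let $\overline B\subset GL_{n+1}$ be the stabiliser of the flag given by the ordered basis
\[
e_n+e_{n+1},\ e_1,\ \ldots,\ e_{n-1},\ e_{n+1}.
\]
After conjugating $N$ and $t$ by an element of $GL_{n+1}(\Z_p)$, we may assume that $\overline B$ is the Borel subgroup which contains $t$ and is opposite to $N$. Over any ring, $GL_n\cap\overline B$ is the upper triangular subgroup of $GL_{n-1}$. This has codimension $D$ in $GL_n$, which is also the codimension of $\overline B$ in $GL_{n+1}$. In particular $\overline B\cdot GL_n$ is Zariski dense.

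Let $\mathbf v_\lambda\in V_\lambda$ be a highest weight vector for $N$, and let $\pr:V_\lambda\to\Q_p$ be the coefficient of $\mathbf v_\lambda$ in the weight decomposition. This functional is an eigenvector for $\overline B$, so by density it does not vanish on $V_\mu\subset V_\lambda$. Fix $\mathbf v\in V_\mu$ with $\pr(\mathbf v)=1$.

To ensure that our twists are cuspidal we impose a supercuspidal condition at an auxiliary prime, as in \cite{Zh}. Let $\ell\ne p$ be split, and let $\vartheta$ be a cuspidal representation of $GL_n(\F_\ell)$, inflated to $GL_n(\Z_\ell)$. As $\pi_\ell$ is generic, its Kirillov model contains the compact induction to $GL_n(\Q_\ell)$ of any nondegenerate character of the maximal unipotent subgroup. Thus $\pi_\ell|_{GL_n(\Z_\ell)}$ contains the Gelfand--Graev representation of $GL_n(\F_\ell)$, and hence $\vartheta$.

Choose a nonzero pure tensor $\phi\in\pi_f$ which is $\vartheta$-isotypic, is fixed by $N_0$, and satisfies $U_t\phi=\alpha_0\phi$ with $\alpha=\alpha_0\lambda(t)$ a unit. Using (\ref{avatar}) for $\bG$, we regard $\pi_f\otimes V_\lambda$ as a space of continuous functions on the compact set $\bG(\Q)\backslash\bG(\A_f)$. Right translation by $\bG(\Q_p)$ is the diagonal action. The function $f=\phi\otimes\mathbf v_\lambda$ satisfies $U_tf=\alpha f$. After scaling, we may assume that it takes values in the ring of integers $\OO$ of a finite extension of $\Q_p$, and that its reduction $\overline f$ to the residue field $\F$ is nonzero.

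Choose $c$ so large that $I=1+p^cM_{n+1}(\Z_p)$ fixes $\phi$ and $\overline f$, and $\pr(g\mathbf v)\equiv1\bmod p$ for $g\in I$. Put $S=K_c\cap\overline B$. Comparing orders modulo each power of $p$ shows that $I=K_c(I\cap\overline B)$, and so
\[
Y:=K_c/S=I/(I\cap\overline B)\simeq N\cap I .
\]
For a locally constant function $\psi:Y\to\OO$ we define
\[
\phi_\psi=\alpha_0^{-k}\sum_{u\in(N\cap I)/N_k}\psi(u)\,ut^k\phi,\qquad\Phi_\psi=\phi_\psi\otimes\mathbf v .
\]
The sum is independent of $k$ when $k$ is large, because $U_t\phi=\alpha_0\phi$. The next lemma is a form of the standard relation between ordinary vectors and parabolic induction \cite{E2}.

\begin{lemma}
\label{measure}
The function $\Phi_\psi$ takes values in $\OO$, and its reduction $\overline\Phi_\psi$ depends only on that of $\psi$. The maps $\psi\mapsto\phi_\psi$ and $\psi\mapsto\overline\Phi_\psi$ are $I$-equivariant, and $\overline\Phi_1\neq0$.
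\end{lemma}

\begin{proof}
We have
\[
\Phi_\psi=\alpha^{-k}\sum_u\psi(u)\,ut^k\big(\phi\otimes\lambda(t)^kt^{-k}u^{-1}\mathbf v\big).
\]
As $k\to\infty$, the operator $\lambda(t)^kt^{-k}$ on $V_\lambda$ tends to $\pr(\cdot)\mathbf v_\lambda$. Translations preserve the supremum norm and $\pr(u^{-1}\mathbf v)\equiv1$, so $\Phi_\psi$ is integral and
\[
\overline\Phi_\psi=\overline\alpha^{-k}\sum_u\overline\psi(u)\,ut^k\overline f
\]
for large $k$. The sum of the translates of $\overline\Phi_1$ by $N_0/(N\cap I)$ is $\overline f$, so $\overline\Phi_1\ne0$.

For $k\ge c$, the group $I\cap t^kGL_{n+1}(\Z_p)t^{-k}$ equals $N_k(I\cap\overline B)$. It is the stabiliser of the subset $N_k$ of $Y$, whose $I$-translates are the sets $uN_k$. It also fixes $t^k\phi$ and $t^k\overline f$, because $t^{-k}(I\cap\overline B)t^k\subset I$. For $g\in I$, our two maps therefore send the indicator function of $g\cdot N_k$ to $\alpha_0^{-k}gt^k\phi$ and $\overline\alpha^{-k}gt^k\overline f$. This proves the equivariance.
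\end{proof}

By weak approximation at $p$ and $\ell$, the image of $\bG(\A_f^{p\ell})$ is dense in $\bG(\Q)\backslash\bG(\A_f)$. We may translate $\phi$ by an element of this group without affecting any of our choices, and so we may assume that
\begin{equation}
\label{nonzero}
\overline\Phi_1(1)\neq0 .
\end{equation}
Let $U\subset\bH(\A_f^p)$ be any compact open subgroup which fixes $\phi$. We use the notation of section \ref{sec12} for this $U$ and $c$, with $x_1=1$, and we restrict the functions $\Phi_\psi$ to $\cX$.

\subsection{Proof of Theorem \ref{main}}
\label{sec33}

For $j\ge c$ let $Y_j=K_j\backslash Y$, and let $\mathcal W_j$ be the $\overline\Q_p$-span of the functions $\Phi_\psi|_\cX$ with $\psi:Y_j\to\OO$. Let $n_j$ be the dimension of the $\overline\Q_p$-span of the maps $T|_{\mathcal W_j}$ for $T\in\T$. We shall show that
\begin{equation}
\label{goal}
\#\{\Sigma\in\cF_j : L(1/2,\Pi\times\Sigma^\vee)\ne0\}\ge n_j\gg p^{jD}.
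\end{equation}

By lemma \ref{measure}, $\phi_\psi$ is fixed by $UK_j$ when $\psi$ is a function on $Y_j$. As $\mathbf v\in V_\mu$, the space $\mathcal W_j$ lies in the sum of the spaces $\sigma_f^{UK_j}\otimes V_\mu$, taken over an orthogonal decomposition of the automorphic forms of weight $\mu$. Suppose that it has nonzero projection to $\sigma$. Both constructions in (\ref{avatar}) commute with restriction to $\bH$, so the period (\ref{period}) is nonzero on $\pi\times\sigma$. Moreover $\sigma_\ell$ contains $\vartheta$, and is therefore supercuspidal. By (A) and (C), $\Sigma$ is cuspidal and $L(1/2,\Pi\times\Sigma^\vee)\neq0$. The map $T|_{\mathcal W_j}$ is a linear function of the eigenvalues $x_\sigma(T)$ for these $\sigma$, and $x_\sigma$ is determined by $\Sigma$. This gives the first inequality in (\ref{goal}).

For the second, define measures $m_a\in\F\llbracket Y\rrbracket$ by $m_a(\overline\psi)=\overline\Phi_\psi(x_a)$. Let $*$ be the anti-involution of $\F\llbracket K_c\rrbracket$ which inverts group elements. By (\ref{matrix}) and the equivariance in lemma \ref{measure}, any $T\in\T\otimes\OO$ satisfies
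\begin{equation}
\label{action}
(T\overline\Phi_\psi)(x_a)=\Big(\sum_bT_{ba}^*m_b\Big)(\overline\psi).
\end{equation}

The group $S$ is generated by the $\exp(p^cE_{ab})$ with $a\le b\le n-1$. If we place these last among the $\kappa_i$, then $\F\llbracket Y\rrbracket$ is the quotient of $\F\llbracket K_c\rrbracket$ by the closed span of the monomials involving them. Its graded module is therefore $\mathcal R\otimes\F$. By (\ref{nonzero}), $m_1$ has a nonzero constant term. The normal subgroup $K_j$ is generated by the $\kappa_i^{p^{j-c}}$, and $\kappa_i^{p^{j-c}}-1=z_i^{p^{j-c}}$ in characteristic $p$. Hence every element of the kernel of $\F\llbracket Y\rrbracket\to\F[Y_j]$ has all its terms in degree at least $p^{j-c}$.

Let $T_1,\ldots,T_D\in\T$ be given by theorem \ref{symbol}. Their symbols $P_1,\ldots,P_D$ are algebraically independent in $\mathcal R$ by lemma \ref{independent}. Let $d_0$ be the largest of their degrees. We claim that the monomials in the $T_i$ of degree less than $p^{j-c}/d_0$ have linearly independent restrictions to $\mathcal W_j$.

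If not, there is a polynomial $H$ over $\OO$ of degree less than $p^{j-c}/d_0$, with nonzero reduction $\overline H$, such that $T=H(T_1,\ldots,T_D)$ kills $\mathcal W_j$. Give the $i$-th variable the weight $\deg P_i$, and let $H_0$ be the part of $\overline H$ of lowest weight. The reduction of $T$ has scalar leading term $H_0(P_1,\ldots,P_D)$, which is nonzero in $\mathcal R\otimes\F$ and has degree less than $p^{j-c}$. The involution $*$ acts on the graded ring by $\xi\mapsto-\xi$. Therefore $\sum_bT_{b1}^*m_b$ has leading term a nonzero constant multiple of $H_0(P_1,\ldots,P_D)$, and so has nonzero image in $\F[Y_j]$. By (\ref{action}), this contradicts the assumption that $T$ kills $\mathcal W_j$.

There are $\gg p^{jD}$ such monomials, which proves (\ref{goal}). Together with proposition \ref{size}, this gives the theorem. \qed

\section{Examples}
\label{sec4}

Let $A/\Q$ be an elliptic curve without complex multiplication, and suppose that $n\not\equiv1\bmod4$. Take $W=E^n$ with the standard form, so that $\bG$ is quasi-split at every finite place \cite[\S6.2]{BCh}. By Newton and Thorne \cite{NT} and quadratic base change, $\Sym^nA_E$ corresponds to a conjugate self-dual cusp form $\Pi$ on $GL_{n+1}(\A_E)$ which is cohomological with trivial coefficients. By the multiplicity formula \cite{KMSW,CZ}, it is the base change of some $\pi$ on $\bG$ with $\pi_\infty$ trivial.

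If $A$ has good ordinary reduction at $p$, the Frobenius eigenvalues $\beta_0,\ldots,\beta_n$ of $\Sym^nA$ at $p$ have valuations $0,\ldots,n$. One eigenvalue of $U_t$ is $\prod_{k=1}^np^{-k(k-1)/2}\beta_0\cdots\beta_{k-1}$, which is a unit. Theorem \ref{main} then gives the following.

\begin{cor}
Let $n\ge2$ with $n\not\equiv1\bmod4$, and let $p>n$ be a prime of good ordinary reduction for $A$ which splits in $E$. If $U$ is sufficiently small, then
\[
L(1/2,\Sym^nA_E\times\Sigma^\vee)\neq0
\]
for a positive proportion of the $\Sigma\in\cF_j(U,0)$ as $j\to\infty$.
\end{cor}

\end{document}
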